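\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\mf}{\mathfrak}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\expec}[1]{\left\langle #1 \right\rangle}
\newcommand{\step}[1]{\medskip\noindent \textit{Step} #1.}

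\title[Absolute continuity of the spectral measure]{Absolute continuity and smoothness of the
spectral measure in stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\small
\noindent {\bf Abstract.}
We determine the spectral type of the generator of the environment viewed by the particle, for
i.i.d.\ uniformly elliptic conductances on $\Z^d$, $d\geq2$, whose law has a lower semicontinuous
density (the uniform law, for instance). On the orthogonal complement of the constants the spectrum
is purely absolutely continuous, and so is the spectrum of every other Floquet fiber. The spectral
measure of the local drift, which represents the homogenized coefficients, has a $C^\infty$ density
between the two spectral edges. On the same interval the density of states is $C^\infty$, and the
averaged Green's function at real energy decays faster than any power. There is no restriction on
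the contrast, and localization is neither assumed nor used.

\vspace{10pt}
\noindent {\bf Keywords:} stochastic homogenization, spectral measure, Bloch waves, density of
states, averaged Green's function.

\vspace{6pt}
\noindent {\bf 2020 Mathematics Subject Classification:} 35B27, 47B80, 60K37, 82B44.
\end{minipage}
\end{center}

\bigskip

\section{Introduction}

\noindent Let the edges of $\Z^d$ carry independent and identically distributed conductances
$\omega_e\in[\alpha,\beta]$, $\alpha>0$, and let $H=-\nabla^*\cdot A\nabla$ be the operator
\begin{equation}\label{eq:H}
H\psi(x)\,=\,\sum_{y\sim x}\omega_{x,y}\big(\psi(x)-\psi(y)\big).
\end{equation}
Its action on stationary functions defines a bounded self-adjoint operator $\cL$ on $L^2(\Omega)$,
and $-\cL$ generates the environment viewed by the particle. Since the works of Papanicolaou and
Varadhan \cite{PV} and of Kipnis and Varadhan \cite{KV}, homogenization has been tied to the
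spectral measure $e_{\mf d}$ of $\cL$ at the local drift $\mf d=\nabla^*\cdot A\xi$, through the
formula
$$
\xi\cdot A_{\mathrm{hom}}\xi\,=\,\expec{\xi\cdot A\xi}-\int\frac1\lambda\dd e_{\mf d}(\lambda).
$$
Gloria and Mourrat \cite{GM} made a numerical method out of this formula, and showed that its
accuracy is decided by the size of $e_{\mf d}((0,\mu))$ for small $\mu$. They conjectured the bound
$e_{\mf d}((0,\mu))\lesssim\mu^{d/2+1}$, which was proved by Gloria, Neukamm and Otto \cite{GNO}.

\medskip
\noindent Such bounds tell how much mass lies near $0$. They do not tell what kind of measure
$e_{\mf d}$ is. In a periodic medium it is a sum of Dirac masses. More generally, the operators
$\cL_k$ obtained by letting $H$ act on functions $e^{ik\cdot x}\times(\text{stationary})$ then have
discrete spectrum, and their eigenfunctions are the Bloch waves. In a random medium one expects
scattering to destroy all Bloch waves and to leave only absolutely continuous spectrum. Approximate
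Bloch waves were constructed at low frequency by Benoit and Gloria \cite{BG}. For random
Schr\"odinger operators, Duerinckx and Shirley \cite{DS} put forward the picture of absolutely
continuous fibers in which the Bloch eigenvalue becomes a resonance, and obtained perturbative
results on finite time scales. The fine results on the averaged Green's function initiated by
Bourgain \cite{B} (see \cite{DLP}) concern the energy $0$. To our knowledge, the spectral type of
$\cL$ was not known for any non-degenerate i.i.d.\ uniformly elliptic law in dimension $d\geq2$.

\medskip
\noindent The obstacle is familiar from the theory of random operators. Averaging over one variable
bounds one entry of the averaged resolvent, as in Wegner's estimate \cite{W}, whereas the resolvent
of $\cL_k$ is a sum of such entries over the whole lattice. Decay of the entries at real energies,
and the closely related smoothness of the density of states, have been obtained in dimension one
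\cite{ST}, at large disorder or in the localized regime \cite{CFS,DKM}, and for models with a
special algebraic structure, such as Cauchy potentials \cite{L} and Gaussian band matrices
\cite{DPS}. For $d\geq3$, however, part of the spectrum of \eqref{eq:H} is expected to be
delocalized.

\bigskip
\noindent In this article we settle the question for all laws with a lower semicontinuous density.
Let $\beta$ be the maximum of the support of the law. In any dimension $d\geq 2$ and at any contrast
we prove that
\begin{itemize}
\item apart from the simple eigenvalue $0$ of $\cL=\cL_0$, every $\cL_k$ has purely absolutely
continuous spectrum, and $e_{\mf d}$ has a density which is $C^\infty$ on $(0,4d\beta)$
(Theorem~\ref{th:ac});
\item the density of states of $H$ is $C^\infty$ on $(0,4d\beta)$, and for $\lambda$ in this
interval $\expec{(H-\lambda-i0)^{-1}(x,0)}$ decays faster than any power of $|x|$
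(Corollary~\ref{cor}).
\end{itemize}
Both statements come from the estimate
\begin{equation}\label{eq:intro}
\big|\expec{\big(\chi(H)e^{-itH}\big)(x,0)}\big|\,\lesssim\,(1+|t|+|x|)^{-N},
\end{equation}
valid for all $N$ and all $\chi\in C^\infty_c((0,4d\beta))$ (Theorem~\ref{th:decay}). It says that
the mean wave dies out at every positive frequency, whether or not the individual waves propagate.

\medskip
\noindent The starting point of the proof is Lloyd's observation \cite{L} that averaging a
resolvent over a Cauchy variable amounts to replacing the variable by $-i$, that is, by an absorber.
A compactly supported law has no Cauchy component. Up to an error $t^{-N}$, though, averaging over
it amounts to replacing the variable by a dissipative \emph{matrix}, which we call a clock: it
records the time the wave has spent on the edge, and absorbs the wave once this time exceeds the
size of the matrix. The replacement of random variables by matrices on a tensor product goes back to
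Mookerjee \cite{M}, and our matrices are Cayley transforms of the compressed shifts of dilation
theory \cite{SNF}. We use clocks in two ways.
\begin{itemize}
\item Clocks of size $t^\varepsilon$, placed on parallel hyperplanes, give deterministic bounds on
the resolvent up to the real axis.
\item Clocks of size $C\ln t$, placed between the hyperplanes, produce absorption. With positive
probability the conductances around such a clock form a resonator, which holds the wave for a time
$C\ln t$ at a cost that is only a small power of $t$.
\end{itemize}
The main step (Proposition~\ref{prop:cell}) shows that a wave cannot avoid the resonators, whatever
the rest of the medium does. It rests on analytic continuation in the conductances. A weighted
estimate in the manner of Combes and Thomas \cite{CT} then confines the wave to a region much
smaller than $t$, and \eqref{eq:intro} follows.

\medskip
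\noindent The constants we obtain are not uniform as the energy tends to $0$ or to $4d\beta$. Laws
with atoms are not covered, and nothing is claimed on the spectral type of $H$ on $\ell^2(\Z^d)$.

\bigskip
\noindent Section~\ref{sec:finite} presents the clocks in the elementary setting of finitely many
variables. Section~\ref{sec:sto} contains the statements and the proofs of the main results. The
resonators are constructed in Appendix~\ref{app}.

\bigskip
\noindent Our notation is as follows:
\begin{itemize}
\item $d\geq2$, and $(\ee_1,\dots,\ee_d)$ is the standard basis of $\Z^d$;
\item $\expec{\cdot}$ is the expectation with respect to the conductances;
\item $(\cdot,\cdot)$ is a Hermitian product, linear in its second argument;
\item for an edge $e=(x,y)$ with $y=x+\ee_i$, we set $v_e=\delta_y-\delta_x$ and
$\nabla_e\psi=v_e^T\psi=\psi(y)-\psi(x)$, so that $H=\sum_e\omega_ev_ev_e^T$;
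\item if $\Psi$ takes values in a Hilbert space, $|\Psi(x)|$ is the norm in that space,
$\|\Psi\|_p$ is the $\ell^p$-norm of $|\Psi|$, and $\|\Psi\|_B$ is its $\ell^2$-norm on a set $B$;
\item $\lesssim$ means $\leq$ up to a constant which does not depend on the time $t$, on the site
$x$, on the spectral parameter, or on the configuration of the medium.
\end{itemize}

\section{The case of finitely many variables}\label{sec:finite}

\subsection{Dissipative representation of averages}

The map $\mathsf x(\zeta)=-i(1+\zeta)/(1-\zeta)$ sends the unit disc to the lower half-plane, and
$\mathsf x(e^{i\varphi})=\cot(\varphi/2)$.

\begin{defi}[clock]\label{def:clock}
Identify $\C^n$ with the polynomials $h=\sum_{j<n}h_j\zeta^j$, and let $J$ be the multiplication by
$\zeta$ modulo $\zeta^n$. The clock of size $n$ is the matrix
$$
X\,=\,\mathsf x(J)\,=\,-i(1+J)(1-J)^{-1}.
$$
We set $Sh=\sum_jh_j$ and $P=\mathrm{diag}(n,n-1,\dots,1)$. For a unit vector $q\in\C^n$, we denote
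by $\nu_q$ the image of the probability measure $|q(e^{i\varphi})|^2\dd\varphi/2\pi$ under
$\varphi\mapsto\cot(\varphi/2)$.
\end{defi}

\begin{lemma}\label{lem:clock}
For all $h\in\C^n$, $s\in\R$ and $u>0$,
\begin{gather}
-\Im(h,Xh)\,=\,|Sh|^2,\qquad -\Im(Ph,Xh)\,\geq\,\tfrac14|h|^2,\label{eq:diss}\\
\|s+uX\|\,\leq\,2n|s+iu|,\qquad\|(s+uX)^{-1}\|\,\leq\,2n|s+iu|^{-1}.\label{eq:norms}
\end{gather}
The same holds for $h$ in the tensor product of $\C^n$ with any Hilbert space.
\end{lemma}

\begin{proof}
Write $h=(1-J)w$, so that $Xh=-i(1+J)w$, $|h|\leq2|w|$ and $w_{n-1}=Sh$. For a Hermitian matrix $B$
we have $-\Im(Bh,Xh)=(w,(B-J^*BJ)w)$. Now $1-J^*J$ is the projection on the last coordinate, and
$P-J^*PJ=1$. This gives \eqref{eq:diss}. The bounds \eqref{eq:norms} follow from
$s+uX=\big((s-iu)-(s+iu)J\big)(1-J)^{-1}$, $\|J\|\leq1$ and $J^n=0$.
\end{proof}

\begin{lemma}\label{lem:rep}
Let $H_0$ be a real symmetric matrix, and for $1\leq j\leq p$ let $v_j$ be a real vector,
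$s_j\in\R$, $u_j>0$, and $q_j\in\C^{n_j}$ a unit vector. Let $X_j$ be the clock acting on the $j$-th
factor of $\bigotimes_j\C^{n_j}$, and $\bq=\bigotimes_jq_j$. Then for $\Im z>0$ and all indices
$x,y$,
\begin{multline*}
\int\Big(H_0+\sum_j(s_j+u_ja_j)v_jv_j^T-z\Big)^{-1}(x,y)\prod_j\nu_{q_j}(\mathrm da_j)\\
=\,\Big(\delta_x\otimes\bq,\Big(H_0\otimes1+\sum_jv_jv_j^T\otimes(s_j+u_jX_j)-z\Big)^{-1}
\delta_y\otimes\bq\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $G(\zeta)$ be the resolvent on the left-hand side at $a_j=\mathsf x(\zeta_j)$. On the unit
polydisc it is holomorphic and bounded by $1/\Im z$, because $\Im a_j<0$. Write
$G(\zeta)=\sum_{\mathbf k}G_{\mathbf k}\zeta^{\mathbf k}$. The equation defining $G$ is an identity
between power series, in which the commuting nilpotent matrices $J_j$ may be substituted for the
$\zeta_j$. Hence the resolvent on the right-hand side is
$\sum_{\mathbf k}G_{\mathbf k}\otimes J^{\mathbf k}$. On the other hand,
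$(\bq,J^{\mathbf k}\bq)$ is the mean of $\zeta^{\mathbf k}\prod_j|q_j(\zeta_j)|^2$ over the torus
$\{|\zeta_j|=1\}$. For $0<r<1$ the mean of $G(r\zeta)\prod_j|q_j(\zeta_j)|^2$ is therefore the
finite sum $\sum_{\mathbf k}r^{|\mathbf k|}G_{\mathbf k}\,(\bq,J^{\mathbf k}\bq)$. We let
$r\uparrow1$ and use dominated convergence.
\end{proof}

\subsection{Two families of laws}

\begin{lemma}\label{lem:laws}
\emph{(i)} Let $\nu$ be a probability measure with a density in $C^\infty_c(\R)$. There are unit
vectors $q\in\C^n$ such that $\|\nu-\nu_q\|_{TV}\leq C_Mn^{-M}$ for all $n$ and $M$.

\noindent\emph{(ii)} Let $n=m+1$, and let $q$ be the unit vector $c\,(1-\zeta)^m$, $c>0$. Then
$\nu_q$ has a density bounded by $2m+1$, it gives mass at most $(2m+1)2^{-m}$ to
$\R\setminus[-1,1]$, and
\begin{equation}\label{eq:student}
(X+i)^{m+1}=0,\qquad S(X+i)^jq=0\quad\text{for }0\leq j<m,\qquad|S(X+i)^mq|\geq1.
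\end{equation}
\end{lemma}

\begin{proof}
(i) The measure on the circle which corresponds to $\nu$ has a smooth density. Its Fourier sum of
degree $n-1$ approximates it uniformly within $C_Mn^{-M}$. After adding the uniform norm of the
error and normalizing, we obtain a non-negative trigonometric polynomial of mean one. By the
Fej\'er--Riesz theorem it equals $|q|^2$ for some $q$ of degree less than $n$.

(ii) We have $c^{-2}=\binom{2m}m$, so that $1\leq4^mc^2\leq2m+1$. With $a=\cot(\varphi/2)$ we have
$|1-e^{i\varphi}|^2=4/(1+a^2)$, and the density of $\nu_q$ is $\pi^{-1}4^mc^2(1+a^2)^{-m-1}$. This
gives the first two claims. Next, $X+i=-2iJ(1-J)^{-1}$, and $Sh$ is the coefficient of $\zeta^m$ in
$h/(1-\zeta)$. Thus $S(X+i)^jq$ is the coefficient of $\zeta^m$ in
$c(-2i)^j\zeta^j(1-\zeta)^{m-j-1}$. For $j<m$ this is a polynomial of degree $m-1$, and for $j=m$
the coefficient is $c(-2i)^m$.
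\end{proof}

\subsection{Propagation of smallness}

We shall need the following form of the two-constants theorem.

\begin{lemma}\label{lem:two}
For $1\leq j\leq p$, let $D_j\subset\C$ be a closed rectangle, $I_j$ a non-degenerate closed segment
of its top side which contains no corner, and $K_j$ a compact subset of its interior. There exist
$C$ and $\kappa\in(0,1]$ such that, for every Hilbert-valued function $h$ which is holomorphic near
$\prod_jD_j$ and bounded by $M>0$ on $\prod_jD_j$,
$$
\sup_{\prod_jK_j}|h|^2\,\leq\,CM^2\Big(M^{-2}\int_{\prod_jI_j}|h|^2\Big)^\kappa.
$$
\end{lemma}

\begin{proof}
Let $M=1$ and $I=\prod_jI_j$. The function $\ln|h|^2$ is non-positive, and subharmonic in each
variable. At a point of $\prod_jK_j$ it is thus at most its integral against the product of the
harmonic measures. On $I$ this product has a density at least $c>0$, uniformly in the point. Hence
$\ln|h|^2\leq c\int_I\ln|h|^2$ on $\prod_jK_j$, and Jensen's inequality gives the claim with
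$\kappa=c|I|$.
\end{proof}

\noindent We denote by $\kappa_0$ the exponent obtained for $p=1$, the rectangle
$[-2,2]+i[-2,0]$, the segment $[-1,1]$ and $K_1=\{-i\}$. It is a numerical constant.

\section{The random conductance model}\label{sec:sto}

\subsection{Notation and main results}

\begin{defi}[environment]\label{def:env}
Let $0<\alpha<\beta$, and let $\nu$ be a lower semicontinuous probability density on $\R$ which
vanishes outside $[\alpha,\beta]$, with $\beta=\sup\{\nu>0\}$. We let $\Omega$ be the set of maps
$\omega$ from the edges of $\Z^d$ to $[\alpha,\beta]$, endowed with the product of the laws $\nu$
and with the shifts $(\theta_y\omega)_{x,x'}=\omega_{x+y,x'+y}$.
\end{defi}

\noindent Any density which is continuous almost everywhere has a lower semicontinuous version. We
use the same letter for a density and for the corresponding law.

\begin{defi}[Floquet fibers]\label{def:fiber}
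For $k\in\T^d=(\R/2\pi\Z)^d$ and $f\in L^2(\Omega)$, we set
$$
\cL_kf(\omega)\,=\,\sum_{y\sim0}\omega_{0,y}\big(f(\omega)-e^{ik\cdot y}f(\theta_y\omega)\big).
$$
This is the self-adjoint operator associated with the form
\begin{equation}\label{eq:form}
\expec{\bar f\cL_kf}\,=\,\sum_{j=1}^d\expec{\omega_{0,\ee_j}\,|e^{ik_j}f\circ\theta_{\ee_j}-f|^2},
\end{equation}
and $0\leq\cL_k\leq4d\beta$. We denote by $e_{f,k}$ its spectral measure at $f$.
\end{defi}

\noindent Thus $\cL=\cL_0$ and $e_{\mf d}=e_{\mf d,0}$, where
$\mf d=\sum_{y\sim0}\omega_{0,y}\,\xi\cdot y$.

\begin{theo}\label{th:ac}
Let $d\geq2$, and let $\nu$ and $\cL_k$ be as in Definitions~\ref{def:env} and~\ref{def:fiber}.
\begin{enumerate}
\item For $k\neq0$, the spectrum of $\cL_k$ is purely absolutely continuous. The same holds for
$\cL_0$ on the orthogonal complement of the constants.
\item If $f$ is a polynomial in finitely many conductances, there exists
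$\varrho_f\in C^\infty(\T^d\times(0,4d\beta))$ such that
$\mathrm de_{f,k}=\varrho_f(k,\lambda)\dd\lambda$ on $(0,4d\beta)$ for every $k$.
\end{enumerate}
In particular, $e_{\mf d}$ is absolutely continuous, and its density is $C^\infty$ on $(0,4d\beta)$.
\end{theo}

\noindent We deduce Theorem~\ref{th:ac} from the following estimate, in which the conductances need
not be identically distributed.

\begin{theo}\label{th:decay}
Let $\mathcal F$ be a finite family of densities as in Definition~\ref{def:env}, which all have the
same positivity set. Let the conductances $\omega_e$ be independent, with densities
$\nu_e\in\mathcal F$. For all $\chi\in C^\infty_c((0,4d\beta))$ and $N\geq1$ there exists $C$,
depending only on $d$, $\mathcal F$, $\chi$ and $N$, such that for all $t\in\R$ and $x\in\Z^d$,
$$
\big|\expec{\big(\chi(H)e^{-itH}\big)(x,0)}\big|\,\leq\,C(1+|t|+|x|)^{-N}.
$$
\end{theo}

\noindent Set $\chi_t(\lambda)=\chi(\lambda)e^{-it\lambda}$. By Jackson's theorem, for all $M$ and
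$p$ there is a polynomial $\Pi_p$ of degree at most $p$ such that
\begin{equation}\label{eq:jackson}
\sup_{[0,4d\beta]}|\chi_t-\Pi_p|\,\leq\,C_M\Big(\frac{1+|t|}{1+p}\Big)^M.
\end{equation}
Since $\Pi_p(H)(x,0)=0$ for $|x|_1>p$, this implies for every environment
\begin{equation}\label{eq:local}
|\chi_t(H)(x,0)|\,\leq\,C_M\Big(\frac{1+|t|}{1+|x|}\Big)^M.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:ac}]
The operator $H$ maps $x\mapsto e^{ik\cdot x}f(\theta_x\omega)$ to
$x\mapsto e^{ik\cdot x}(\cL_kf)(\theta_x\omega)$. Hence, for two monomials $f$ and $g$,
\begin{equation}\label{eq:fiber}
\expec{g\,\chi_t(\cL_k)f}\,=\,\sum_{x\in\Z^d}e^{ik\cdot x}
\expec{g\,(f\circ\theta_x)\,\chi_t(H)(x,0)}.
\end{equation}
Indeed, this holds with $\Pi_p$ in place of $\chi_t$, and we may let $p\to\infty$ by
\eqref{eq:jackson} and \eqref{eq:local}. The weight $g\,(f\circ\theta_x)$ is a monomial of degree
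$\deg f+\deg g$. Up to a bounded normalization, it turns the law of $\omega$ into a product law
whose factors are proportional to $a^j\nu(a)$ with $j\leq\deg f+\deg g$. By Theorem~\ref{th:decay},
the terms of \eqref{eq:fiber} are $O((1+|t|+|x|)^{-N})$ for all $N$. By linearity, for a polynomial
$f$ the Fourier transform of $\chi\,e_{f,k}$ and all its derivatives in $k$ decay faster than any
power of $t$. This proves (2).

Let $f\in L^2(\Omega)$ be non-zero. Since $\omega_e<\beta$ almost surely, \eqref{eq:form} is
strictly less than $4d\beta\expec{|f|^2}$, so that $4d\beta$ is not an eigenvalue. If $\cL_kf=0$,
then $f\circ\theta_{\ee_j}=e^{-ik_j}f$ for all $j$. As the shifts are mixing, $f$ is constant and
$k=0$. Finally, if $B\subset(0,4d\beta)$ is a Borel set of Lebesgue measure zero, the projection
$1_B(\cL_k)$ vanishes on polynomials by (2), hence on $L^2(\Omega)$. This proves (1). The last
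statement follows because $\expec{\mf d}=0$.
\end{proof}

\noindent The next four subsections prove Theorem~\ref{th:decay}. Estimate \eqref{eq:local} handles
bounded $t$ and the range $|x|_1>t^2$, and complex conjugation handles negative $t$. By a partition
of unity, it therefore suffices to prove the following: \emph{for all $\lambda_0\in(0,4d\beta)$ and
$N\geq1$ there exists $\rho>0$ such that, if $\chi$ is supported in
$[\lambda_0-\rho/2,\lambda_0+\rho/2]$, then}
\begin{equation}\label{eq:goal}
|\expec{\chi_t(H)(x,0)}|\,\lesssim\,t^{-N}\qquad\text{for $t$ large and }|x|_1\leq t^2.
\end{equation}

\subsection{The medium with clocks}\label{sec:medium}

Fix $\lambda_0$ and $N$. The common positivity set of the densities is open and has supremum
$\beta$. We can thus choose $s$ and $u\in(0,1]$ such that
\begin{equation}\label{eq:s}
\lambda_0<4ds,\qquad\lambda_0\neq2ds,
\end{equation}
and such that all densities of $\mathcal F$ are bounded below by a positive constant on
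$U=[s-3u,s+3u]\subset[\alpha,\beta]$. We set
$$
D=[\alpha,\beta]+i[-4u,0],\qquad N'=3N+2d+1,\qquad m=\lceil2N'\log_2t\rceil.
$$
The other parameters do not depend on $t$, and are chosen in the following order.
\begin{itemize}
\item First, $\gamma\in(0,1)$ is so small that
\begin{equation}\label{eq:Theta}
\Theta\,:=\,(1-\gamma)^{-2m/\kappa_0}\,\lesssim\,t^{1/(10d)}.
\end{equation}
\item Then $r$ and $\rho$ are given by Lemma~\ref{lem:res} below, and $R=2r+6$.
\item Then $\varepsilon>0$ is small (see Subsection~\ref{sec:end}), and we set
$n=\lceil t^\varepsilon\rceil$ and $\ell=\lceil\varepsilon\ln t\rceil$.
\item Last, $\delta>0$ is small (see \eqref{eq:adm}).
\end{itemize}
We write $A\preceq B$ if $A\lesssim t^{K\varepsilon}B$ for large $t$, with an exponent $K$ which
\emph{does not depend on $\varepsilon$ or $\delta$}. It may depend on $R$ and $\rho$. Thus $m$, $n$
and $C^\ell$ are all $\preceq1$. The spectral parameter always satisfies
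\begin{equation}\label{eq:z}
\Im z>0,\qquad|z-\lambda_0|\leq\rho\leq\lambda_0/2.
\end{equation}

\begin{defi}[walls and cells]\label{def:geom}
Let $\Lambda=(\Z/L\Z)^d$ with $L=R\lceil t^2\rceil$. A \emph{wall site} is a site with $x_1\in R\Z$,
and a \emph{wall edge} is an edge with at least one such endpoint. The other sites are partitioned
into \emph{cells}, the translates by $R\Z^d$ of
$$
Q=\{1,\dots,R-1\}\times\{0,\dots,R-1\}^{d-1},\qquad\text{with center }o=(R/2,\dots,R/2).
$$
The \emph{inner edges} of $Q$ are those with both endpoints in $Q$. Among them, the \emph{core
edges} are those with both endpoints in $\{|x-o|_\infty\leq r-1\}$, and the others are the
\emph{shell edges}. The $2d$ core edges which contain $o$ are the \emph{central edges}.
\end{defi}

\noindent Note that $0$ is a wall site, and that $Q\supset\{|x-o|_\infty\leq r+2\}$. We identify
$\Lambda$ with $[-L/2,L/2)^d\cap\Z^d$, give its edge $(x,x+\ee_j)$ the conductance
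$\omega_{x,x+\ee_j}$, and call $H_\Lambda$ the resulting operator.

\medskip
\noindent We attach a clock to each wall edge and to each central edge.
\begin{itemize}
\item Let $e$ be a wall edge. By lower semicontinuity we can write
$\nu_e=(1-\delta)\nu_e'+\delta\nu_e''$ with two probability densities, $\nu'_e$ being in
$C^\infty_c$. We fix one such decomposition for each element of $\mathcal F$. The clock $X_e$ has
size $n$, and $q_e$ is given by Lemma~\ref{lem:laws}(i) for $\nu_e'$.
\item Let $e$ be a central edge. The clock $X_e$ has size $m+1$, and $q_e$ is given by
Lemma~\ref{lem:laws}(ii). Let $\nu_e'$ be the law of $s+ua$, where $a$ has law $\nu_{q_e}$
conditioned on $[-1,1]$. Its density is $O(m)$ and supported in $U$, so that
$n^{-1}\nu'_e\leq\nu_e/2$ for large $t$. We write $\nu_e=n^{-1}\nu_e'+(1-n^{-1})\nu_e''$, and note
that $\nu''_e\geq\nu_e/2$.
\end{itemize}
Let $\mf h$ be the tensor product of the spaces of all these clocks, and $\bq=\bigotimes_eq_e$. The
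operators $X_e$, $P_e$ and $S_e$ act on the factor of index $e$.

\begin{defi}[configuration]\label{def:conf}
A configuration $\sigma$ assigns to each edge $e$ of $\Lambda$ either a number $\sigma_e\in D$ or
the symbol $*$. The symbol is allowed on wall edges and central edges only, and the edge is then said
to be \emph{clocked}. We set $\hat\omega_e=X_e$ on clocked wall edges, $\hat\omega_e=s+uX_e$ on
clocked central edges, and $\hat\omega_e=\sigma_e$ otherwise. On $\ell^2(\Lambda;\mf h)$ we define
$$
\bH^\sigma=\sum_ev_ev_e^T\otimes\hat\omega_e,\qquad\bG^\sigma=(\bH^\sigma-z)^{-1},\qquad
\Psi^\sigma=\bG^\sigma(\delta_0\otimes\bq).
$$
\end{defi}

\noindent By Lemma~\ref{lem:clock}, for large $t$,
\begin{equation}\label{eq:omega}
\Im(h,\hat\omega_eh)\leq0,\qquad\|\hat\omega_e\|+\|\hat\omega_e^{-1}\|\lesssim n.
\end{equation}
In particular $\|\bG^\sigma\|\leq1/\Im z$, and $\bG^\sigma$ is a holomorphic function of the
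numerical values $\sigma_e$ in a neighborhood of their range.

\medskip
\noindent We let $\E$ be the expectation for the following random configuration. The $\sigma_e$ are
independent. A wall edge is clocked with probability $1-\delta$, and a central edge with probability
$1/n$; if it is not clocked, $\sigma_e$ has law $\nu_e''$. On all other edges $\sigma_e$ has law
$\nu_e$.

In the two decompositions of $\nu_e$ above, replace $\nu'_e$ by $\nu_{q_e}$ for wall edges, and by
the image of $\nu_{q_e}$ under $a\mapsto s+ua$ for central edges. By Lemma~\ref{lem:laws} this
changes each law by $O(t^{-N'})$ in total variation. The resolvent of $H_\Lambda$ is bounded by
$1/\Im z$ for all real conductances. Applying Lemma~\ref{lem:rep} conditionally on $\sigma$, we
obtain
\begin{equation}\label{eq:rep}
\Big|\expec{(H_\Lambda-z)^{-1}(x,0)}-\E\big(\bq,\Psi^\sigma(x)\big)\Big|
\,\lesssim\,\frac{t^{2d-N'}}{\Im z}.
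\end{equation}

\medskip
\noindent The next lemma provides the resonators. Seen from a central edge, a well-chosen core
surrounded by an absorbing shell responds almost as if the resolvent had a single pole, at the real
conductance $s$. The proof is in Appendix~\ref{app}.

\begin{lemma}[resonator]\label{lem:res}
There exist $r\geq2$, $0<\rho\leq\min\{u,\lambda_0/2\}$, and numbers $c_e\in[s-u,s+u]$ indexed by
the core edges, all depending only on $d,\alpha,\beta,\lambda_0,s,u$ and $\gamma$, with the
following property. Let $e_0$ be a central edge of a cell $Q$, and let $\sigma$ be a configuration
such that $\sigma_{e_0}=s-iu$, $\sigma_e\in[c_e-\rho,c_e+\rho]$ on the other core edges of $Q$, and
$\Im\sigma_e=-u$ on the shell edges of $Q$. Then for $z$ as in \eqref{eq:z}, in the operator norm on
$\mf h$,
$$
\big\|u\,v_{e_0}^T\bG^\sigma v_{e_0}-i\big\|\,\leq\,\gamma.
$$
\end{lemma}

\subsection{A priori estimates}

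Call a wall site \emph{sound} if its $2d$ edges are all clocked, and call a site \emph{guarded} if
it is a sound wall site or a neighbor of one. A \emph{directed path} is a path whose steps all lie
in $\{\ee_1,\,2\ee_1,\,\ee_1\pm\ee_j\ (j\geq2)\}$, or all lie in the opposite of this set. A
configuration is \emph{admissible} if every directed path of $\ell$ steps contains a guarded site.
This property depends on the wall edges only.

A directed path of $\ell$ steps comes within distance $1$ of at least $\ell/R-2$ different
hyperplanes $\{x_1=jR\}$. If it contains no guarded site, then each of these hyperplanes has a site,
determined by the path, which is not sound. These events are independent, and each has probability
at most $2d\delta$. We can therefore choose $\delta$ so small that
\begin{equation}\label{eq:adm}
\E[1_{\sigma\text{ not admissible}}]\,\leq\,2L^d(2d)^\ell(2d\delta)^{\ell/R-2}\,\lesssim\,t^{-N'}.
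\end{equation}

\begin{lemma}\label{lem:apriori}
Let $\sigma$ be admissible, let $W:\Lambda\to[0,1]$, and let $B$ be either a cell or the empty set.
Let $\Psi:\Lambda\to\mf h$ vanish on $B$, and set $f=1_{\Lambda\setminus B}(\bH^\sigma-iW-z)\Psi$.
Then
\begin{equation}\label{eq:apriori}
\|\Psi\|_\infty^2\,\preceq\,\sum_x|\Psi(x)||f(x)|+\|f\|_\infty^2.
\end{equation}
In particular, $\|\Psi\|_\infty\preceq\|f\|_1$.
\end{lemma}

\begin{proof}
We proceed in two steps.

\step{1} Gradients on the clocked edges.

\noindent Let $e$ be clocked. Since $\Psi$ vanishes on $B$,
$$
(P_e\Psi,f)\,=\,\sum_{e'}(P_e\nabla_{e'}\Psi,\hat\omega_{e'}\nabla_{e'}\Psi)-(P_e\Psi,(z+iW)\Psi).
$$
The operator $P_e$ is positive and commutes with $\hat\omega_{e'}$ for $e'\neq e$, so that all the
terms on the right-hand side have a non-positive imaginary part. We keep the term $e'=e$ and use
\eqref{eq:diss}. Denoting by $g$ the maximum of $|\nabla_e\Psi|$ over the clocked edges, we get
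\begin{equation}\label{eq:virial}
g^2\,\lesssim\,n\sum_x|\Psi(x)||f(x)|.
\end{equation}

\step{2} From the clocked edges to all sites.

\noindent Let $Y=ng+\|f\|_\infty$. At a sound wall site $x$, which is never in $B$, the equation
expresses $(z+iW(x))\Psi(x)$ in terms of $f(x)$ and of gradients on clocked edges. Since
$\Re z\geq\lambda_0/2$, we have $|\Psi|\lesssim Y$ at $x$, and then at all guarded sites.

Let $x$ be a site such that $x'=x-\ee_1\notin B$. If the edge $(x',x)$ is clocked, then
$|\Psi(x)|\leq|\Psi(x')|+g$. Otherwise its conductance has modulus at least $\alpha$, and we solve
the equation at $x'$ for $\Psi(x)$. The clocked edges at $x'$ contribute $O(ng)$. In both cases,
\begin{equation}\label{eq:sweep}
|\Psi(x)|\,\leq\,C_0\max\big\{|\Psi(x-y)|:\ y=\ee_1,\,2\ee_1,\,\ee_1\pm\ee_j\ (j\geq 2)\big\}+CY,
\end{equation}
where $C_0\geq2$ depends only on $d,\alpha,\beta$. The symmetric inequality holds if
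$x+\ee_1\notin B$.

Starting from any site $x\notin B$, we move to a site which achieves the maximum in
\eqref{eq:sweep}, and repeat until we reach a guarded site or a site of $B$. By admissibility this
takes at most $\ell$ steps. If $B$ is a cell we have to choose the direction. Translate so that $B$
lies in $\{1\leq x_1\leq R-1\}$. We use \eqref{eq:sweep} if the starting site has
$-L/2\leq x_1\leq R-1$, and the symmetric inequality otherwise. As $\ell\ll L$, the equation is then
never needed at a site of $B$. We conclude that $\|\Psi\|_\infty\lesssim C_0^\ell\,Y$, which
together with \eqref{eq:virial} gives \eqref{eq:apriori}.
\end{proof}

\noindent Taking $B=\emptyset$ and $W=0$, we have for every admissible $\sigma$
\begin{equation}\label{eq:G}
\|\bG^\sigma f\|_\infty\,\preceq\,\|f\|_1,
\end{equation}
however small $\Im z$ is. If two admissible configurations differ only on the inner edges of a cell
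$Q$, then \eqref{eq:G} and the resolvent identity
\begin{equation}\label{eq:resolvent}
\Psi^{\sigma'}\,=\,\Psi^\sigma-\bG^{\sigma'}(\bH^{\sigma'}-\bH^\sigma)\Psi^\sigma
\end{equation}
show that
\begin{equation}\label{eq:compare}
\|\Psi^{\sigma'}\|_Q\,\preceq\,\|\Psi^\sigma\|_Q.
\end{equation}
In an absorbing cell there is also a lower bound on the resolvent.

\begin{lemma}\label{lem:lower}
Let $\sigma$ be admissible, and assume that on every inner edge of a cell $Q$ it takes a numerical
value with $\Im\sigma_e\leq-u$. If $f$ is supported in a set $F$ of two sites of $Q$, then
$\|f\|_2\preceq\|\bG^\sigma f\|_F$.
\end{lemma}

\begin{proof}
Let $\Phi=\bG^\sigma f$. The imaginary part of $(\Phi,(\bH^\sigma-z)\Phi)=(\Phi,f)$ gives
$u\sum_{e\text{ inner}}|\nabla_e\Phi|^2\leq\|f\|_2\|\Phi\|_F$. Pick a site of $Q\setminus F$ whose
edges are all inner. The equation bounds $|z\Phi|$ at this site by gradients on inner edges. Since
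$Q$ is connected,
$$
\|\Phi\|_Q^2\,\lesssim\,\|f\|_2\|\Phi\|_F.
$$
Outside $Q$ we have $(\bH^\sigma-z)1_{\Lambda\setminus Q}\Phi=-(\bH^\sigma-z)1_Q\Phi$.
Lemma~\ref{lem:apriori} with $B=Q$ thus gives $\|\Phi\|_\infty\preceq\|\Phi\|_Q$, and the equation on
$F$ gives $\|f\|_2\preceq\|\Phi\|_Q$. Hence $\|f\|_2^2\preceq\|f\|_2\|\Phi\|_F$.
\end{proof}

\subsection{Absorption in one cell}

In view of \eqref{eq:diss}, we measure the absorption in a cell $Q$ by
$$
\mf a_Q(\sigma)\,=\,\sum_{e\text{ central in }Q,\ \sigma_e=*}|S_e\nabla_e\Psi^\sigma|^2.
$$
Let $\E_Q$ be the expectation over the inner edges of $Q$ alone.

\begin{prop}\label{prop:cell}
Let $Q$ be a cell, and fix an admissible configuration on the edges which are not inner edges of
$Q$. Then, uniformly in this configuration, and with $\Theta$ as in \eqref{eq:Theta},
$$
\E_Q\|\Psi^\sigma\|_Q^2\,\preceq\,\Theta\;\E_Q\,\mf a_Q(\sigma).
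$$
\end{prop}

\begin{proof}
Let $M$ be the supremum of $\|\Psi^\sigma\|_Q$ over all the configurations of the inner edges allowed
by Definition~\ref{def:conf}, complex values included. It is finite, and we may assume that $M>0$.
Set
$$
\vartheta\,=\,M^{-2}\,\E_Q\,\mf a_Q.
$$
We shall prove that $1\preceq\Theta\vartheta$, which implies the claim. When the inner edges carry
numerical values $a=(a_e)$, we write $\Psi^a$ and $\bG^a$. We proceed in four steps.

\step{1} A formula for the absorbed amplitude.

\noindent Fix a central edge $e_0$, and let $a'$ be a family of values in $D$ for the other inner
edges. Let $\varphi(a')=\nabla_{e_0}\Psi^\sigma$ and $\Gamma(a')=u\,v_{e_0}^T\bG^\sigma v_{e_0}$ be
computed with $\sigma_{e_0}=s-iu$, and let $\varphi_*(a')=\nabla_{e_0}\Psi^\sigma$ be computed with
$\sigma_{e_0}=*$. The two values of $\hat\omega_{e_0}$ differ by $u(X_{e_0}+i)$, so that by the
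resolvent identity
$$
\varphi_*\,=\,\varphi-\Gamma\,(X_{e_0}+i)\varphi_*.
$$
When $e_0$ is not clocked, $\bH^\sigma$ acts trivially on the factor of index $e_0$. So does
$\Gamma$, and $\varphi$ is the tensor product of $q_{e_0}$ with a vector of the other factors. Hence
$\varphi_*=\sum_{j\leq m}(-\Gamma)^j(X_{e_0}+i)^j\varphi$, and by \eqref{eq:student} only the term
$j=m$ survives when we apply $S_{e_0}$. The function $h(a')=S_{e_0}\varphi_*(a')$ therefore
satisfies
\begin{equation}\label{eq:amp}
|h(a')|\,\geq\,|\Gamma(a')^m\varphi(a')|.
\end{equation}
Both $h$ and $\varphi$ are holomorphic, with $|\varphi|\leq2M$ and $|h|\leq2\sqrt{m+1}\,M$.

\step{2} Smallness of $\varphi$ on resonators.

\noindent With probability at least $1/(2n)$, the edge $e_0$ is the only clocked inner edge. The
other inner edges then have densities bounded below on $U$. Hence
\begin{equation}\label{eq:h-real}
\int_{\{a'_e\in U\text{ for all }e\}}|h(a')|^2\dd a'\,\preceq\,M^2\vartheta.
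\end{equation}
Let $\mathcal B$ be the real box defined by $|a'_e-c_e|\leq\rho$ on the core edges other than $e_0$,
and by $|a'_e-s|\leq u$ on the shell edges. Let $\mathbf 1$ be the indicator of the shell edges. For
$a'\in\mathcal B$ we apply Lemma~\ref{lem:two} to the function of \emph{one} variable
$w\mapsto h(a'+uw\mathbf 1)$ on $[-2,2]+i[-2,0]$:
$$
|h(a'-iu\mathbf 1)|^2\,\preceq\,M^2\Big(M^{-2}\int_{-1}^1|h(a'+uw\mathbf 1)|^2\dd w\Big)^{\kappa_0}.
$$
It is essential that the exponent here does not depend on $r$. We integrate over $\mathcal B$, and
use Jensen's inequality and \eqref{eq:h-real}. At the points of $\mathcal B-iu\mathbf 1$,
Lemma~\ref{lem:res} gives $\|\Gamma-i\|\leq\gamma$, so that $|h|\geq(1-\gamma)^m|\varphi|$ by
\eqref{eq:amp}. We obtain
\begin{equation}\label{eq:phi-box}
\int_{\mathcal B}|\varphi(a'-iu\mathbf 1)|^2\dd a'\,\preceq\,(1-\gamma)^{-2m}M^2\vartheta^{\kappa_0}
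\,=\,M^2(\Theta\vartheta)^{\kappa_0}.
\end{equation}

\step{3} Smallness at the center of an absorbing cell.

\noindent Let $a^*$ be the family equal to $s-2iu$ on all inner edges, and for $j\geq1$ let
$\Delta_j$ be the closed polydisc of center $a^*$ and radius $2^{-j}u$. We apply
Lemma~\ref{lem:two} to $\varphi$, in all its variables. For the core edges we use the rectangle $D$
and the segment $[c_e-\rho,c_e+\rho]$. For the shell edges we use the rectangle
$D\cap\{\Im\leq-u\}$ and the segment $[s-u,s+u]-iu$. By \eqref{eq:phi-box}, there is $\kappa>0$,
independent of $\varepsilon$, $\delta$ and $t$, such that
$$
|\varphi(a')|\,\preceq\,\mu\,:=\,M(\Theta\vartheta)^\kappa
\qquad\text{whenever }|a'_e-a_e^*|\leq u/2\text{ for all }e.
$$
We may take the same $\kappa$ for the $2d$ central edges. By \eqref{eq:resolvent} and \eqref{eq:G},
changing the value on $e_0$ from $s-iu$ to another point of $D$ multiplies $|\nabla_{e_0}\Psi|$ by a
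factor $\preceq1$. Thus $|\nabla_e\Psi^a|\preceq\mu$ for all $a\in\Delta_1$ and all central edges
$e$. The equation at $o$ has no source, and $|z|\geq\lambda_0/2$. Therefore
\begin{equation}\label{eq:seed}
\sup_{a\in\Delta_1}|\Psi^a(x)|\,\preceq\,\mu\qquad\text{for $x=o$ and for }x\sim o.
\end{equation}

\step{4} From the center to the whole cell.

\noindent Call a site $x\in Q$ \emph{controlled} if $\sup_{\Delta_j}|\Psi^a(x)|\preceq\mu$ for some
$j$ independent of $t$. We claim that a site $x\in Q$ is controlled in each of the following cases:
\begin{itemize}
\item[(a)] $x$ has a controlled neighbor $x'$ whose other neighbors are all controlled sites of $Q$;
\item[(b)] $x$ has two distinct controlled neighbors $x'$ and $x''$.
\end{itemize}
In case (a) it suffices to solve the equation at $x'$ for $\Psi^a(x)$. In case (b), let $e'$ and
$e''$ be the edges joining $x$ to $x'$ and to $x''$. They are inner edges, and
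$$
\big(\partial_{a_{e'}}-\partial_{a_{e''}}\big)\Psi^a\,=\,-\bG^a\big(v_{e'}v_{e'}^T
-v_{e''}v_{e''}^T\big)\Psi^a\,=\,-\bG^a(f+f'),
$$
where
$$
f=(\delta_{x''}-\delta_{x'})\otimes\Psi^a(x),\qquad
f'=(\delta_x-\delta_{x''})\otimes\Psi^a(x'')-(\delta_x-\delta_{x'})\otimes\Psi^a(x').
$$
The unknown $\Psi^a(x)$ has become a source supported in $F=\{x',x''\}$. Suppose that $x'$ and $x''$
are controlled on $\Delta_j$, and let $a\in\Delta_{j+1}$. By Cauchy's estimate the derivatives of
$\Psi^a$ are $\preceq\mu$ on $F$, and by \eqref{eq:G} so is $\bG^af'$. Hence
$\|\bG^af\|_F\preceq\mu$, and Lemma~\ref{lem:lower} gives $|\Psi^a(x)|\preceq\mu$. This proves the
claim.

By \eqref{eq:seed} and rule (b), the cube $\{|x-o|_\infty\leq1\}$ is controlled (argue by induction
on the number of non-zero coordinates of $x-o$). Suppose now that a box with all sides of at least
$3$ sites is controlled, and that the layer adjacent to one of its faces lies in $Q$. Rule (a),
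applied at a site $x'$ in the interior of the face, controls one site of the layer. Rule (b) then
controls the others one after another, each having one controlled neighbor in the layer and one in
the face. After at most $R^d$ applications of the rules, all of $Q$ is controlled.

In particular $\|\Psi^{a^*}\|_Q\preceq\mu$. By \eqref{eq:compare},
$$
M\,\preceq\,\|\Psi^{a^*}\|_Q\,\preceq\,M(\Theta\vartheta)^\kappa.
$$
Since $\kappa$ does not depend on $\varepsilon$ or $\delta$, this gives $1\preceq\Theta\vartheta$.
\end{proof}

\begin{rem}
Rule (b) uses the fact that two edges at the same site can be varied separately. It is what reaches
the corners of $Q$, which the equation alone does not determine. For this reason the proof does not
apply as it stands to a random potential.
\end{rem}

\subsection{Complete proof of the decay estimate}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{th:decay}]
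We prove \eqref{eq:goal} in three steps. Let $\eta=t^{-2N-1}$ and $z=\lambda+i\eta$, with
$|\lambda-\lambda_0|\leq\rho/2$. We write $\E'[\,\cdot\,]=\E[\,\cdot\,1_{\sigma\text{ admissible}}]$,
and drop the superscript $\sigma$.

\step{1} Exponential decay of $\Psi$.

\noindent Let $\tau=t^{-1/(5d)}$ and $w(x)=\exp(2\tau\,\mathrm{dist}(x,0))$, for the graph distance
on $\Lambda$. We claim that, if $\varepsilon$ is small enough,
\begin{equation}\label{eq:CT}
Z\,:=\,\E'\sum_xw(x)|\Psi(x)|^2\,\lesssim\,t.
\end{equation}
Note that $Z$ is finite, and that $w$ is comparable to a constant $w_Q$ on each cell $Q$ and its
neighbors. For $e=(x,y)$ we have
$\nabla_e(w\Psi)=w(x)\nabla_e\Psi+(w(y)-w(x))\Psi(y)$ and $|w(y)-w(x)|\lesssim\tau w(x)$. We take
the imaginary part of $(w\Psi,(\bH-z)\Psi)=(\Psi(0),\bq)$, and keep among the dissipative terms those
of the clocked central edges. By \eqref{eq:diss} and \eqref{eq:omega},
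$$
\sum_Qw_Q\,\mf a_Q\,\lesssim\,|\Psi(0)|+n\tau\sum_xw(x)|\Psi(x)|^2.
$$
For admissible $\sigma$ we have $|\Psi(0)|\preceq1$ by \eqref{eq:G}. If $x$ is a wall site, then
$x+\ee_1$ and all its neighbors other than $x$ belong to cells. By \eqref{eq:omega}, the equation at
$x+\ee_1$ bounds $|\Psi(x)|$ by the values of $|\Psi|$ at these sites, up to a factor $\preceq1$.
With Proposition~\ref{prop:cell}, this yields
$$
Z\,\preceq\,\sum_Qw_Q\,\E'\|\Psi\|_Q^2\,\preceq\,\Theta\sum_Qw_Q\,\E'\mf a_Q
\,\preceq\,\Theta\,(1+\tau Z).
$$
We choose $\varepsilon$ so small that the total factor $t^{K\varepsilon}$ is at most $t^{1/(20d)}$.
By \eqref{eq:Theta} the coefficient of $Z$ on the right-hand side is then $O(t^{-1/(20d)})$, and
\eqref{eq:CT} follows for large $t$.

\step{2} Approximation of the averaged resolvent by a slowly varying function.

\noindent Let $W$ be the indicator of $\{\mathrm{dist}(x,0)>t^{1/(4d)}\}$, and
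$\bG_W=(\bH-iW-z)^{-1}$. Let $\sigma$ be admissible and $\Phi=\bG_Wf$. Dissipation gives
$\|W\Phi\|_2^2\leq\|\Phi\|_2\|f\|_2$. On the $O(t^{1/4})$ sites where $W=0$ we use
\eqref{eq:apriori}. Thus $\|\Phi\|_2^2\preceq t^{1/4}(\|\Phi\|_2\|f\|_2+\|f\|_2^2)$, and after
decreasing $\varepsilon$ if necessary,
\begin{equation}\label{eq:GW}
\|\bG_W\|\,\lesssim\,t^{1/2}.
\end{equation}
The medium of Subsection~\ref{sec:medium} does not depend on $\lambda$, and
$\partial_\lambda^j\bG_W=j!\,\bG_W^{j+1}$. Hence the function
$$
F_x(\lambda)\,=\,\E'\big(\delta_x\otimes\bq,\bG_W(\delta_0\otimes\bq)\big)
$$
satisfies
\begin{equation}\label{eq:F}
|F_x^{(j)}(\lambda)|\,\leq\,C_j\,t^{(j+1)/2}\qquad\text{for all }j\geq0.
\end{equation}
Moreover $\Psi=\bG_W(\delta_0\otimes\bq)-i\bG_WW\Psi$, and
$\E'\|W\Psi\|_2^2\lesssim t\exp(-2t^{1/(20d)})$ by \eqref{eq:CT}. Combining this with
\eqref{eq:rep}, \eqref{eq:adm}, \eqref{eq:GW} and the choice of $N'$, we obtain
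\begin{equation}\label{eq:approx}
\big|\expec{(H_\Lambda-\lambda-i\eta)^{-1}(x,0)}-F_x(\lambda)\big|\,\lesssim\,t^{-N}.
\end{equation}

\step{3} Proof of \eqref{eq:goal}.

\noindent For $p=\lceil t^2\rceil$ we have $\Pi_p(H)\delta_0=\Pi_p(H_\Lambda)\delta_0$, so that by
\eqref{eq:jackson} we may replace $H$ by $H_\Lambda$ in \eqref{eq:goal}. The $\frac12$-H\"older
seminorm of $\chi_t$ is $O(t^{1/2})$. Hence the convolution of $\chi_t$ with the Poisson kernel of
width $\eta$ differs from $\chi_t$ by $O((\eta t)^{1/2})=O(t^{-N})$, uniformly. As $H_\Lambda$ is
real and symmetric, we deduce from \eqref{eq:approx} that
\begin{align*}
\expec{\chi_t(H_\Lambda)(x,0)}
&=\frac1\pi\int\chi_t(\lambda)\,\Im\expec{(H_\Lambda-\lambda-i\eta)^{-1}(x,0)}\dd\lambda+O(t^{-N})\\
&=\frac1\pi\int e^{-it\lambda}\chi(\lambda)\,\Im F_x(\lambda)\dd\lambda+O(t^{-N}).
\end{align*}
After $j$ integrations by parts, \eqref{eq:F} bounds the last integral by $C_jt^{(1-j)/2}$. We take
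$j\geq2N+1$, and the proof is complete.
\end{proof}

\subsection{Density of states and averaged Green's function}

We close with two consequences for the operator $H$ on $\ell^2(\Z^d)$. Its density of states measure
is $B\mapsto\expec{1_B(H)(0,0)}$.

\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{th:ac}:
\begin{enumerate}
\item the density of states measure has a $C^\infty$ density on $(0,4d\beta)$;
\item for every compact interval $I\subset(0,4d\beta)$ and all $j,N\geq0$,
$$
\sup_{\lambda\in I,\ 0<\eta\leq1}\big|\partial_\lambda^j\expec{(H-\lambda-i\eta)^{-1}(x,0)}\big|
\,\lesssim\,(1+|x|)^{-N}.
$$
As $\eta\downarrow0$, the convolution operator $\expec{(H-\lambda-i\eta)^{-1}}$ converges in
operator norm on $\ell^p(\Z^d)$, for all $1\leq p\leq\infty$ and $\lambda\in I$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (1) is Theorem~\ref{th:decay} at $x=0$, by Fourier inversion. For (2), choose
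$\chi\in C^\infty_c((0,4d\beta))$ equal to $1$ near $I$, and write for $z=\lambda+i\eta$
$$
(H-z)^{-1}\,=\,i\int_0^\infty e^{itz}\chi(H)e^{-itH}\dd t+(1-\chi(H))(H-z)^{-1}.
$$
Theorem~\ref{th:decay} controls the first term and its derivatives in $\lambda$. The second term and
its derivatives are smooth functions of $H$, uniformly up to $\eta=0$, so that their kernels decay
as in \eqref{eq:local}. By dominated convergence, the averaged kernels converge in $\ell^1(\Z^d)$ as
$\eta\downarrow0$.
\end{proof}

\begin{rem}
For constant conductances and $\lambda$ in the spectrum, the resolvent has norm $1/\eta$ on
$\ell^2(\Z^d)$. By (2), disorder of any strength makes its average bounded. In the same way,
Theorem~\ref{th:ac} shows that the function $\mu\mapsto\int(\mu+\lambda)^{-1}\dd e_{\mf d}(\lambda)$,
from which the approximations of $A_{\mathrm{hom}}$ in \cite{GM} are built, has smooth boundary
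values on both sides of the cut $(-4d\beta,0)$. In a periodic medium its singularities are poles.
\end{rem}

\appendix

\section{Proof of Lemma~\ref{lem:res}}\label{app}

\noindent We take the center of $Q$ as the origin, and set $\square_j=\{|x|_\infty\leq j\}$. The
constants $C$ and $c$ depend only on $d,\alpha,\beta,\lambda_0,s,u$, and $C_r$ may also depend on
$r$. We proceed in three steps.

\step{1} There exist conductances $c_e\in[s-u,s+u]$ on $\Z^d$, equal to $s$ on the central edges,
and a real function $\psi$, such that the corresponding operator $H^c$ satisfies
\begin{equation}\label{eq:mode}
H^c\psi=\lambda_0\psi,\qquad|\psi(x)|\leq Ce^{-c|x|},\qquad
|\nabla_e\psi|=\frac{\lambda_0}{2ds}\ \text{ on the central edges}.
\end{equation}

\noindent Let $\lambda_1=\lambda_0/d$. We first construct on $\Z$ conductances $c_j$ for the edges
$(j,j+1)$ and a solution $g$ at energy $\lambda_1$, with the symmetries $c_{-j-1}=c_j$ and
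$g_{-j}=g_j$. Set $c_0=s$, $g_0=1$ and $g_1=1-\lambda_1/(2s)$, so that the equation holds at $0$. For
$j\geq1$ let $Y_j=(g_j,\,c_{j-1}(g_j-g_{j-1}))$. Writing $I(Y)$ for the second coordinate of $Y$ and
$\mathsf e=(1,0)$, the equation at $j$ reads
$$
Y_{j+1}=TY_j+\tau_j\,I(TY_j)\,\mathsf e,\qquad\tau_j=\frac1{c_j}-\frac1s,\qquad
T=\begin{pmatrix}1-\lambda_1/s&1/s\\-\lambda_1&1\end{pmatrix}.
$$
The matrix $T$ has determinant $1$, and by \eqref{eq:s} its trace lies in $(-2,2)\setminus\{0\}$.
For a suitable Euclidean structure on $\R^2$, it is thus a rotation whose angle is not a multiple of
$\pi/2$. In this structure,
$$
|Y+\tau I(Y)\mathsf e|^2\,=\,|Y|^2+2\tau B(Y)+O(\tau^2|Y|^2),\qquad B(Y)=I(Y)\,(Y\cdot\mathsf e).
$$
The quadratic form $B$ vanishes only on the line $\R\mathsf e$ and on its orthogonal. Hence
$\max\{|B(Y)|,|B(TY)|\}\geq c|Y|^2$. Fix a small $\tau_*>0$. In each pair of consecutive steps, we
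take $\tau_j=\pm\tau_*$ at a step where $|B|$ is large, with the sign opposite to that of $B$, and
$\tau_j=0$ at the other step. This multiplies $|Y|$ by at most a fixed factor less than $1$, and
keeps $c_j$ in $[s-u,s+u]$. So $g$ decays exponentially.

We now give the edge $(x,x+\ee_j)$ of $\Z^d$ the conductance $c_{x_j}$, and set
$\psi(x)=\prod_jg_{x_j}$. This yields \eqref{eq:mode}.

\step{2} Let $\sigma$ be as in the lemma, $\bG=\bG^\sigma$, and
$\mathcal A=\{r-1\leq|x|_\infty\leq r+1\}$. Then
\begin{equation}\label{eq:shell}
\|1_{\mathcal A}\bG1_{\mathcal A}\|\leq C,\qquad\|1_{\square_{r+1}}\bG1_{\square_{r+1}}\|\leq C_r.
\end{equation}

\noindent Let $f$ be supported in $\square_{r+1}$, let $\Phi=\bG f$, and let $V^2$ be the sum of
$|\nabla_e\Phi|^2$ over the shell edges. Dissipation gives $uV^2\leq|(\Phi,f)|$. At a site with
$|x|_\infty\in\{r,r+1\}$ all edges are shell edges, and the equation expresses $z\Phi(x)$ in terms of
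$f(x)$ and of the gradients on these edges. A site with $|x|_\infty=r-1$ is joined to such a site by
a shell edge. Therefore
$$
\|\Phi\|_{\mathcal A}\,\leq\,C(V+\|f\|_2)\,\leq\,C\big(|(\Phi,f)|^{1/2}+\|f\|_2\big).
$$
For $f$ supported in $\mathcal A$ this gives the first bound. In general, we solve the equation at
$x-\ee_1$ for $\Phi(x)$, for $x\in\square_{r-2}$ in increasing order of $x_1$. This gives
$\|\Phi\|_{\square_{r+1}}\leq C_r(\|\Phi\|_{\mathcal A}+\|f\|_2)$, and the second bound follows.

\step{3} Conclusion.

\noindent Let $\psi_r=1_{\square_r}\psi$, $v=v_{e_0}$ and $\varkappa=-iu\,v^T\psi$, so that
$|\varkappa|=u\lambda_0/(2ds)$. All the edges which meet $\square_r$ carry numerical values. Hence
$(\bH^\sigma-z)\psi_r$ is a scalar function (tensored with the identity of $\mf h$), which we write
as
$$
(\bH^\sigma-z)\psi_r\,=\,\varkappa v+b,\qquad\text{and likewise}\qquad
\psi_r^T(\bH^\sigma-z)\,=\,(\varkappa v+b)^T.
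$$
The term $\varkappa v$ is the contribution of the difference $\sigma_{e_0}-c_{e_0}=-iu$. We split
$b=b_1+b_2$, where $b_1=(H'-\lambda_0)\psi_r$, and $H'$ has the conductances $c_e$ on the core and
$\sigma_e$ on the shell. By \eqref{eq:mode}, $b_1$ is supported in $\mathcal A$, and
$\|b_1\|_2\leq Ce^{-cr}$. The remainder $b_2$ comes from $z-\lambda_0$ and from the differences
$\sigma_e-c_e$ on the other core edges. It is supported in $\square_r$, and $\|b_2\|_2\leq C\rho$.

From $\varkappa\,\bG v=\psi_r-\bG b$ and $\varkappa\,v^T\bG=\psi_r^T-b^T\bG$ we get
$$
\varkappa^2\,v^T\bG v\,=\,\varkappa\,v^T\psi_r-\psi_r^Tb+b^T\bG b.
$$
Since $u\,v^T\psi_r/\varkappa=i$, the bounds \eqref{eq:shell} yield
$$
\|u\,v^T\bG v-i\|\,\leq\,Ce^{-cr}+C_r\rho.
$$
We choose $r$ so that the first term is at most $\gamma/2$, and then $\rho$ so that the second one
is at most $\gamma/2$. \qed

\end{document}
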